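\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\R{{\mathbb R}}
\def\N{{\mathbb N}}
\def\Z{{\mathbb Z}}
\def\B{{\mathbb B}}
\def\CB{{\mathcal B}}
\def\CE{{\mathcal E}}
\def\CF{{\mathcal F}}
\def\CH{{\mathcal H}}
\def\CL{{\mathcal L}}
\def\CN{{\mathcal N}}
\def\CO{{\mathcal O}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Op}{Op}

\title[The resolvent at a degenerate maximum]{Semiclassical resolvent estimates at a degenerate maximum point of the potential}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Resolvent estimate, critical energy, escape function, Lipschitz stratification}

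\begin{document}

\begin{abstract}
We estimate the resolvent of a semiclassical Schr\"odinger operator near the top $E_0$ of a potential barrier, in any dimension, for an arbitrary maximum of finite type. This includes every isolated maximum of an analytic potential. If $E_0-V$ vanishes to order $2m$ and is bounded from below by $c|x|^{2\mu}$, the resolvent is $\CO(h^{-\kappa-\delta})$ for all $\delta>0$, where $\kappa=1+\frac{m}{m+1}(1-\frac1\mu)<2$. This exponent is optimal when $m\geq2$ and $\mu$ is a multiple of $m$, and polynomial bounds can fail at a flat maximum. The proof constructs an escape function from a Lipschitz stratification and resolution of singularities.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the operator
\begin{equation}
P=-\frac{h^2}{2}\Delta+V(x)
\end{equation}
on $L^2(\R^n)$, where $V$ is a smooth short range potential, at energies close to the value $E_0>0$ taken by $V$ at a maximum point. Our purpose is to determine, without any non-degeneracy assumption on this maximum, the size as $h\to0$ of
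\begin{equation}
\CN(E,h)=\big\Vert\<x\>^{-\alpha}(P-E-i0)^{-1}\<x\>^{-\alpha}\big\Vert,\qquad \alpha>1/2 .
\end{equation}

Semiclassical scattering theory starts from a bound on this quantity. At a non-trapping energy it is $\CO(h^{-1})$, a fact on which the expansion of the scattering amplitude by D.~Robert and H.~Tamura \cite{RoTa} depends. Trapping forces a loss of at least a logarithm \cite{BBR}, and may produce exponential growth. In the trapping case, the results on the scattering amplitude in \cite{Mi,Al}, and the propagation estimates of K.~Datchev and A.~Vasy \cite{DaVa}, all require $\CN$ to be polynomially bounded.

A non-degenerate maximum is well understood. The nearby resonances have been located by J.~Sj\"ostrand \cite{Sj} and by P.~Briet, J.-M.~Combes and P.~Duclos \cite{BCD}, and S.~Nakamura \cite{Na} has proved that $\CN=\CO(h^{-2})$. I.~Alexandrova, J.-F.~Bony and T.~Ramond \cite{ABR} have obtained the sharp bound $\CO(h^{-1}|\ln h|)$ and computed the scattering amplitude. Their proof uses the hyperbolicity of the fixed point and its smooth stable and unstable manifolds.

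Degenerate critical points have been studied mainly for problems which reduce to one dimension. H.~Christianson and J.~Wunsch \cite{ChWu} have found the sharp bound $h^{-2m/(m+1)}$ for a maximum of type $-x^{2m}$. Inflection points and infinite degeneracies on warped products are treated in \cite{ChMe,Ch}; see \cite{Wu} for a survey. To our knowledge, no polynomial bound was available at a general degenerate maximum, even for analytic potentials in the plane.

The obstacle is already present in classical mechanics. For $E_0-V=(y-z^2)^2+z^6$, the function $x\cdot\nabla V$ changes sign arbitrarily close to $0$, so that the usual virial argument fails. In general the graph of $V$ has curved ridges and furrows at many scales, and a particle may oscillate for a long time in a furrow. Showing that it eventually leaves is a form of the converse of the Lagrange--Dirichlet theorem. V.~Palamodov \cite{Pa} has introduced for this problem the idea of a vector field $v$, obtained through resolution of singularities, which expands Euclidean lengths and decreases $V$; see also J.~M.~Burgos \cite{Bu}. We borrow this idea but not their results, since the quantum problem requires uniform bounds on three derivatives of $v$.

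Here we treat all maxima of finite type, and we obtain an exponent which is given by two classical invariants of the singularity. The main step is the construction of a field $v$ whose Jacobian matrix is, up to a bounded error, a symmetric matrix larger than $\ln(1/|x|)$ down to the scale of the wavelength. Its growth rate in each direction is the logarithm of the inverse of the distance over which $V$ is essentially constant in that direction. These distances are read from a Lipschitz stratification in the sense of T.~Mostowski \cite{Mos}. The large logarithm absorbs all the errors due to gluing and quantization. It also replaces the bound on the double commutator in E.~Mourre's method \cite{Mou}, which is not available here.

Our results are stated in Section \ref{s2}. Section \ref{s3} contains the geometric preparation, and $v$ is built in Section \ref{s4}. The commutator argument near the critical point is carried out in Section \ref{s5}, and the resolvent estimate is deduced in Section \ref{s6}. The lower bounds are proved in Appendix \ref{sa}.

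\section{Assumptions and main results}\label{s2}

Let $p(x,\xi)=\frac12\xi^2+V(x)$, and let $K(E)$ be the set of points of $p^{-1}(E)$ whose $H_p$-trajectory is bounded. We make the following assumptions.
\begin{itemize}
\item[\bf(A1)] $V\in C^\infty(\R^n;\R)$ and $\partial^\beta V=\CO(\<x\>^{-\sigma-|\beta|})$ for some $\sigma>1$ and all $\beta\in\N^n$.
\item[\bf(A2)] $V(0)=E_0>0$, and there are $c>0$ and $\mu\geq1$ such that $E_0-V(x)\geq c|x|^{2\mu}$ near $0$.
\item[\bf(A3)] $K(E_0)=\{(0,0)\}$.
\end{itemize}
By the \L ojasiewicz inequality, (A2) holds at any strict local maximum (with $E_0>0$) near which $V$ is analytic. Under (A2), the order of vanishing of $E_0-V$ at $0$ is an even integer $2m\leq2\mu$. We put
\begin{equation}
\kappa=1+\frac{m}{m+1}\Big(1-\frac1\mu\Big)\in[1,2[ .
\end{equation}

\begin{theorem}\label{main}
Assume {\rm(A1)--(A3)}. There exists $\eta>0$ such that, for all $\alpha>1/2$ and $\delta>0$,
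\begin{equation}
\CN(E,h)\lesssim h^{-\kappa-\delta},
\end{equation}
uniformly for $|E-E_0|\leq\eta$ and $h$ small enough. In particular, $\CN(E,h)=o(h^{-2})$.
\end{theorem}

The polynomial bound assumed in the works quoted above thus holds at every barrier top of finite type. By Kato's theory of smooth operators \cite[Section XIII.7]{ReSi}, the theorem also bounds the time spent near the barrier: with $I=[E_0-\eta,E_0+\eta]$,
\begin{equation*}
\int_\R\big\Vert\<x\>^{-\alpha}e^{-itP/h}\mathbf 1_I(P)u\big\Vert^2dt\lesssim h^{1-\kappa-\delta}\Vert u\Vert^2 .
\end{equation*}

The next result shows that the exponent is the right one and that (A2) cannot be removed.

\begin{theorem}\label{lower}
{\rm(i)} Under {\rm(A1)} and {\rm(A2)}, $\CN(E_0,h)\gtrsim h^{-2m/(m+1)}$. This is $h^{-\kappa}$ when $\mu=m$.

{\rm(ii)} Let $n\geq2$, $m\geq2$, and let $\mu$ be a positive integer multiple of $m$. There is a potential satisfying {\rm(A1)--(A3)} with these values of $m$ and $\mu$, polynomial near $0$, such that $\CN(E_0,h)\gtrsim h^{-\kappa+\delta}$ for all $\delta>0$.

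{\rm(iii)} There is a potential with a strict maximum $E_0$ at $0$, satisfying {\rm(A1)} and {\rm(A3)}, such that for every $\eta>0$ there is $c>0$ with $\sup_{|E-E_0|\leq\eta}\CN(E,h)\geq e^{c/h}$ for $h$ small.
\end{theorem}

By (ii), the order of vanishing does not determine the growth of the resolvent when $n\geq2$, in contrast with the one-dimensional case. For $m=\mu=1$, the logarithmic bounds of \cite{ABR,BBR} are more precise than Theorem \ref{main}, and they show that $\delta$ cannot always be taken to be $0$. We do not claim optimality for the remaining pairs $(m,\mu)$.

We now describe the escape function. Let $W$ be real-analytic near $0\in\R^n$, vanishing at $0$ to order exactly $q\geq1$. No sign condition is imposed on $W$. We fix a cube $\Omega=[-r_0,r_0]^n$ so small that $W$ is analytic near $\Omega$, that $|x|\leq1/4$ and $|W|\leq1/4$ on $\Omega$, and that some derivative of order $q$ has no zero in $\Omega$. The local wavelength and the corresponding energy are
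\begin{equation}\label{rho}
\rho(x)=\min_{|\beta|\leq q}\Big(\frac{h^2}{|\partial^\beta W(x)|}\Big)^{\frac1{2+|\beta|}},\qquad \CE(x)=\frac{h^2}{\rho(x)^2}.
\end{equation}
All the constants below are independent of $h$ and of the points of $\Omega$, and $a\simeq b$ means $a\lesssim b\lesssim a$.

\begin{theorem}\label{field}
For $h$ small enough, there exist a smooth vector field $v$ on $\Omega$ and symmetric matrices $\Lambda(x)$, with $\rho(x)\leq\Lambda(x)\leq|x|+\rho(x)$, such that
\begin{gather}
v=x\ln(1/|x|)+\CO(|x|+\rho),\label{v1}\\
Dv=-\ln\Lambda+\CO(1),\qquad D^2v=\CO(\rho^{-1}),\qquad D^3v=\CO(\rho^{-2}),\label{v2}\\
v\cdot\nabla W=W\ln(1/\CE)+\CO(\CE).\label{v3}
\end{gather}
Moreover, along any integral curve $x(s)$ of $v$ in $\Omega$, we have for $|s|\leq|\ln h|^{-2}$
\begin{equation}\label{v4}
\rho(x(s))\simeq\rho(x(0)),\qquad \ln\Lambda(x(s))=\ln\Lambda(x(0))+\CO(1).
\end{equation}
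\end{theorem}

As a by-product we get another proof of the instability theorem of \cite{Pa,Bu}, with an explicit escape time.

\begin{corollary}\label{class}
Let $V$ be analytic and non-constant near $0$. There is a ball centered at $0$ in which no trajectory of energy $V(0)-\eta$, $\eta>0$, can stay during a time interval longer than $\pi\sqrt{2/\eta}$. In particular, an equilibrium which is not a local minimum of an analytic potential is Lyapunov unstable.
\end{corollary}

\section{Geometry near the critical point}\label{s3}

In this section and the next one, $W$ is as in Theorem \ref{field}, and $\B$ is the closed unit ball of $\R^n$.

\subsection{The local wavelength}

The function $\rho$ and the inequality \eqref{FP} come from the uncertainty principle of C.~Fefferman and D.~H.~Phong \cite{Fe}; see also Z.~Shen \cite{Sh}.

\begin{lemma}\label{wave}
The function $\rho$ is Lipschitz on $\Omega$, uniformly in $h$, and
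\begin{equation}\label{rho2}
h\lesssim\rho\lesssim h^{\frac2{q+2}},\qquad |W|\leq\CE\leq|W|+Ch^{2/3},\qquad \rho|\nabla W|\lesssim\CE .
\end{equation}
If $W\geq0$ on $\Omega$, then for all $u\in H^1$ supported in $\frac12\Omega$,
\begin{equation}\label{FP}
\int\CE|u|^2\lesssim\int h^2|\nabla u|^2+W|u|^2 .
\end{equation}
\end{lemma}

\begin{proof}
The bounds \eqref{rho2} follow from \eqref{rho}. At each point, $|\partial^\beta W|\leq\CE\rho^{-|\beta|}$ for $|\beta|\leq q$, with equality for the indices $\beta$ which realize the minimum in \eqref{rho}. The derivatives of order $q+1$ are $\CO(1)=\CO(\CE\rho^{-q})$. For a minimizing $\beta$ we thus have $|\nabla\partial^\beta W|\lesssim|\partial^\beta W|/\rho$, and the corresponding function in \eqref{rho} has a bounded gradient at that point. Hence $\rho$ is uniformly Lipschitz.

Choose $c>0$ such that $\rho\simeq\rho(x)$ on $B(x,c\rho(x))$. The function $y\mapsto W(x+\rho(x)y)/\CE(x)$ is, up to $\CO(\rho)$ in $C^1(\B)$, a polynomial of degree at most $q$ and of norm $\simeq1$. If $W\geq0$, it follows that $W\gtrsim\CE(x)$ on a ball of radius $\simeq\rho(x)$ contained in $B(x,c\rho(x))$. The Poincar\'e inequality gives \eqref{FP} with both integrals taken over $B(x,c\rho(x))$. We conclude by summing over a covering with bounded overlap.
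\end{proof}

\subsection{Lipschitz vector fields}

We identify $\R^n$ with $\R^n\times\{0\}\subset\R^{n+1}$. Let $X$ be the union of $\Omega$ and of the graphs over $\Omega$ of the functions $\partial^\beta W$, $|\beta|\leq q$. This is a compact subanalytic set. By a theorem of A.~Parusi\'nski \cite[Section 1]{Par} (see also \cite[Section 2]{NgVa}), it has a Lipschitz stratification compatible with $\{0\}$, $\Omega$ and these graphs. We use it in the following form. There are compact subanalytic sets $\emptyset=X^{-1}\subset X^0\subset\dots\subset X^n=X$ with two properties.
\begin{itemize}
\item[(S1)] Each $S^k=X^k\setminus X^{k-1}$ is empty or a smooth manifold of dimension $k$. The sets $\{0\}$, $\Omega$ and the graphs are unions of connected components of the $S^k$'s.
\item[(S2)] For $a\in S^k$ let $T_a=T_aS^k$, and call a field $w$ tangent if $w(a)\in T_a$ wherever it is defined. If $k\geq1$ and $Y$ is compact with $X^{k-1}\subset Y\subset X^k$, every $L$-Lipschitz tangent field on $Y$ extends to a $CL$-Lipschitz tangent field on $X^k$.
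\end{itemize}
Let $\CL$ be the set of $1$-Lipschitz tangent fields on $X$. They vanish on $X^0$, which contains $0$. Applying (S2) to $Y=X^{k-1}\cup\{a\}$, and then to $X^k,\dots,X^{n-1}$, we see that
\begin{equation}\label{ext}
a\in S^k,\ k\geq1,\ e\in T_a,\ |e|\leq\dist(a,X^{k-1})\quad\Longrightarrow\quad e=w(a)\text{ for some }w\in C\CL .
\end{equation}
For $x\in\Omega$, we define the symmetric convex compact set
\begin{equation*}
\CB(x)=\{w(x);\ w\in\CL\}\subset\R^n .
\end{equation*}
We denote $d_k=d_k(x)=\dist(x,X^k)$, and we choose $a_k=a_k(x)\in X^k$ with $|x-a_k|=d_k$. Notice that $d_0\leq|x|$ and $d_n=0$. By convention $d_{-1}=1$. If $k\geq1$ and $d_{k-1}>2d_k$, then $a_k\in S^k$ and $\dist(a_k,X^{k-1})\geq d_{k-1}/2$.

\begin{lemma}\label{box}
Let $x,y\in\Omega$.

{\rm(i)} $\CB(x)\subset|x|\B$ and $\CB(y)\subset\CB(x)+|x-y|\B$.

{\rm(ii)} If $\zeta\in\CB(x)$ and $f=\partial^\beta W$ with $|\beta|\leq q$, then $|\zeta\cdot\nabla f(x)|\lesssim|f(x)|$.

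{\rm(iii)} Let $r\geq0$ and $\zeta\in\R^n$. If $\dist(\zeta,T_{a_k})\leq d_k+r$ for each $k$ such that $a_k\in S^k$, then $\zeta\in C(\CB(x)+r\B)$.
\end{lemma}

\begin{proof}
The first point is clear. For (ii), let $\zeta=w(x)$ with $w\in\CL$. At the point $(x,f(x))$ the field $w$ is tangent to the graph of $f$, so it has the form $(\zeta',\zeta'\cdot\nabla f(x))$. The Lipschitz condition gives $|\zeta'-\zeta|\leq|f(x)|$ and $|\zeta'\cdot\nabla f(x)|\leq|f(x)|$, and (ii) follows.

For (iii), we construct $w_k\in C\CL$ such that $|w_k(x)-\zeta|\lesssim d_k+r$. Since $T_{a_0}=\{0\}$, we can take $w_0=0$. If $d_{k-1}\leq2d_k+r$, we take $w_k=w_{k-1}$. Otherwise $a_k\in S^k$, and there is $\zeta'\in T_{a_k}$ with $|\zeta'-\zeta|\leq d_k+r$. The vector $\zeta'-w_{k-1}(a_k)$ belongs to $T_{a_k}$ and is $\CO(d_{k-1})$. By \eqref{ext}, we can add to $w_{k-1}$ an element of $C\CL$ so that the sum $w_k$ satisfies $w_k(a_k)=\zeta'$. Then $|w_k(x)-\zeta|\lesssim d_k+r$. The case $k=n$ is the assertion.
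\end{proof}

By John's ellipsoid theorem, there is a symmetric matrix $\Lambda_0(x)\geq0$ such that $\Lambda_0(x)\B\subset\CB(x)\subset\sqrt n\,\Lambda_0(x)\B$. We need no regularity in $x$. We set
\begin{equation*}
\Lambda(x)=\Lambda_0(x)+\rho(x).
\end{equation*}
For any symmetric $N\geq0$ and any $t\geq0$, we have $(N+t)\B\subset N\B+t\B\subset2(N+t)\B$. Lemma \ref{wave} and Lemma \ref{box} (i) therefore give
\begin{equation}\label{ell}
\Lambda(y)\B\subset C\big(\Lambda(x)+|x-y|\big)\B .
\end{equation}

The elements of $\CL$ extend to Lipschitz fields on $\R^{n+1}$. By uniqueness for ordinary differential equations and induction on $k$, their flows preserve each connected component of each $S^k$.

\begin{lemma}\label{flow}
Let $\Psi$ be a composition of flows of elements of $\CL$, of total duration $\tau\leq1$. For $x\in\Omega$ and $0<r\leq1$, we have $\rho(\Psi x)\simeq\rho(x)$ and
\begin{equation*}
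\big\Vert\ln(\Lambda_0(\Psi x)+r)-\ln(\Lambda_0(x)+r)\big\Vert\lesssim1+\tau|\ln r| .
\end{equation*}
\end{lemma}

\begin{proof}
By Lemma \ref{box} (ii), $|\partial^\beta W(\Psi x)|\simeq|\partial^\beta W(x)|$ for $|\beta|\leq q$. This proves the first statement.

We extend $\Lambda_0$ by $0$ in the last coordinate of $\R^{n+1}$, and we put $\Pi_t=\Lambda_0(\Lambda_0+t)^{-1}$. Let $\pi_a$ be the orthogonal projection on $T_a$. We claim that, for $a\in S^k$ and $|x-a|\lesssim t$,
\begin{equation}\label{Pi}
\Vert\Pi_t(x)-\pi_a\Vert\lesssim\frac{|x-a|}{t}+\frac{t}{\dist(a,X^{k-1})},
\end{equation}
where the last term is omitted if $k=0$. Indeed, $\Pi_t-\pi_a=(1-\pi_a)\Pi_t-\pi_a(1-\Pi_t)$. Since $|w(x)-w(a)|\leq|x-a|$ for $w\in\CL$, we have $\Vert(1-\pi_a)\Lambda_0(x)\Vert\leq|x-a|$, which bounds the first part. If $e\in T_a$ is a unit vector, \eqref{ext} shows that $\dist(a,X^{k-1})e\in C\Lambda_0(x)\B+\CO(|x-a|)$. Applying $1-\Pi_t=t(\Lambda_0+t)^{-1}$ bounds the second part.

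By Gronwall's lemma, $\Psi$ and $\Psi^{-1}$ differ from the identity by $2\tau$-Lipschitz maps. Considering secants of the strata, we get $\Vert\pi_{\Psi a}-\pi_a\Vert\lesssim\tau$. When $2d_k<t<d_{k-1}$, we apply \eqref{Pi} to $(x,a_k)$ and to $(\Psi x,\Psi a_k)$, and we obtain
\begin{equation*}
\Vert\Pi_t(\Psi x)-\Pi_t(x)\Vert\lesssim\tau+d_k/t+t/d_{k-1}.
\end{equation*}
This is trivially true for $d_k\leq t\leq2d_k$. The intervals $[d_k,d_{k-1}]$ cover $]0,1]$, and the lemma follows from the formula
\begin{equation*}
\ln(\Lambda_0+r)=\ln(\Lambda_0+1)-\int_r^1(1-\Pi_t)\frac{dt}{t}.\qedhere
\end{equation*}
\end{proof}

\subsection{Logarithmic vectors}

Resolution of singularities enters only through the next lemma. We use the convention $0\ln(1/0)=0$.

\begin{lemma}\label{hiro}
Let $Y\subset\R^N$ be compact and subanalytic, and let $f_1,\dots,f_l$ be analytic near $Y$. For each $y\in Y$, there is an analytic arc $\gamma:\,]-\varepsilon,\varepsilon[\,\to Y$ with $\gamma(0)=y$ and
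\begin{equation*}
(f_i\circ\gamma)'(0)=f_i(y)\ln\big(1/|f_i(y)|\big)+\CO(|f_i(y)|),\qquad i=1,\dots,l,
\end{equation*}
uniformly with respect to $y$.
\end{lemma}

\begin{proof}
By Hironaka's uniformization and normal crossings theorems \cite[Theorem 0.1 and Corollary 4.9]{BiMi}, $Y$ is the image of a compact analytic manifold by an analytic map $\pi$ with the following property. In finitely many charts with bounded coordinates $z$, each $f_i\circ\pi$ is either $0$ or of the form $U_i(z)z^{\beta_i}$, with $U_i$ and $1/U_i$ bounded in $C^1$. If $y=\pi(z)$, we take $\gamma(s)=\pi(z+s\dot z)$ with $\dot z_j=z_j\ln(1/|z_j|)$. The derivative of $z^{\beta_i}$ along $\dot z$ is $z^{\beta_i}\ln(1/|z^{\beta_i}|)$, and that of $U_i$ is $\CO(|U_i|)$.
\end{proof}

\begin{proposition}\label{theta}
There is a map $\theta:\Omega\to\R^n$, not necessarily continuous, such that
\begin{gather}
\theta=x\ln(1/|x|)+\CO(|x|),\qquad \theta\cdot\nabla W=W\ln(1/|W|)+\CO(|W|),\label{t1}\\
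\theta(x)\in C|\ln h|\big(\CB(x)+h\B\big),\label{t2}
\end{gather}
and, for $|x-y|\leq\sqrt n\,t$,
\begin{equation}\label{t3}
\theta(y)-\theta(x)-(y-x)\ln(1/t)\in C\big(\Lambda(x)+t\big)\B .
\end{equation}
\end{proposition}

\begin{proof}
If the coordinates of a vector $b$ satisfy $\dot b_i=b_i\ln(1/|b_i|)+\CO(|b_i|)$, then $\dot b=b\ln(1/|b|)+\CO(|b|)$. We apply Lemma \ref{hiro} to $Y=\Omega\times X^0\times\dots\times X^n$ at the point $(x,a_0(x),\dots,a_n(x))$. The functions $f_i$ are $W(x)$ and the coordinates of $x$ and of all the $x-a_k$. Let $\theta(x)$ be the $x$-component of $\gamma'(0)$. Then \eqref{t1} holds. If $a_k\in S^k$, the $a_k$-component of $\gamma'(0)$ belongs to $T_{a_k}$, and so
\begin{equation}\label{t4}
\dist\big(\theta(x)-(x-a_k)\ln(1/d_k),\,T_{a_k}\big)\lesssim d_k .
\end{equation}
Since $d_k\ln(1/d_k)\lesssim|\ln h|(d_k+h)$, Lemma \ref{box} (iii) gives \eqref{t2}.

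Now we apply Lemma \ref{hiro} to $Y\times Y$, with the above functions on each factor together with the coordinates of $y-x$. We obtain a vector $\theta'$ satisfying \eqref{t4} at $x$, and a vector $\theta''$ satisfying \eqref{t4} at $y$, such that
\begin{equation*}
\theta''-\theta'=(y-x)\ln(1/|x-y|)+\CO(|x-y|)=(y-x)\ln(1/t)+\CO(t).
\end{equation*}
Lemma \ref{box} (iii) with $r=0$ shows that $\theta(x)-\theta'\in C\CB(x)$ and $\theta(y)-\theta''\in C\CB(y)$. With \eqref{ell}, this proves \eqref{t3}.
\end{proof}

\section{Construction of the escape function}\label{s4}

We regularize $\theta$ scale by scale. At scale $t$, we correct only the directions in which $\Lambda$ is smaller than a constant times $t$. The other directions keep the rate of expansion which they have acquired at coarser scales.

\subsection{Successive approximations}

Let $t_j=2^{-j}r_0$ for $j\in\N$, and let $\chi\in C_0^\infty(]-1,1[^n)$ be a non-negative function whose integer translates sum to $1$. The constant $M\geq1$ is fixed below. For $z\in\Omega\cap t_j\Z^n$ we set, omitting the index $j$,
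\begin{gather*}
\chi_z(x)=\chi\big((x-z)/t_j\big),\qquad \Omega_z=\Omega\cap\big(z+[-t_j,t_j]^n\big),\\
\theta_z(x)=\theta(z)+(x-z)\ln(1/t_j),\qquad Q_z=\mathbf 1_{[0,Mt_j]}\big(\Lambda(z)\big).
\end{gather*}
The $\chi_z$'s form a partition of unity on $\Omega$, and $Q_z$ is an orthogonal projection. We define smooth fields on $\Omega$ by $v_0=0$ and
\begin{equation}\label{rec}
v_{j+1}=v_j+\sum_z\chi_zG_z,\qquad G_z=Q_z(\theta_z-v_j).
\end{equation}
Let $N(x)=\Lambda(x)+Mt_j$. For $x\in\Omega_z$, \eqref{ell} and \eqref{t3} give, with $C$ independent of $M$,
\begin{equation}\label{N}
\begin{gathered}
\Vert N(z)^{-1}N(x)\Vert\leq C,\qquad \big|N(z)^{-1}(\theta_z(x)-\theta(x))\big|\leq C,\\
\Vert Q_zN(z)\Vert\leq2Mt_j,\qquad (1-Q_z)N(z)\B\subset2\Lambda(z)\B\subset C(\Lambda(x)+t_j)\B .
\end{gathered}
\end{equation}

\begin{lemma}\label{val}
If $M$ is large enough, then $v_j(x)-\theta(x)\in C(\Lambda(x)+t_j)\B$ for all $j\in\N$ and $x\in\Omega$.
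\end{lemma}

\begin{proof}
Fix $x$, and let $e_1,\dots,e_n$ be an orthonormal basis of eigenvectors of $\Lambda(x)$, with eigenvalues $\ell_1,\dots,\ell_n$. We put
\begin{equation*}
g_j=v_j(x)-\theta(x),\qquad K_j=\max_i\frac{|g_j\cdot e_i|}{\ell_i+Mt_j}.
\end{equation*}
We have to show that $K_j$ is bounded, knowing that $K_0$ is. By \eqref{rec},
\begin{equation*}
g_{j+1}=\sum_z\chi_z(x)\Big((1-Q_z)g_j+Q_z\big(\theta_z(x)-\theta(x)\big)\Big).
\end{equation*}
Hence \eqref{N} gives, with $C_0\geq1$ independent of $M$,
\begin{equation*}
|g_{j+1}\cdot e_i|\leq C_0K_j(\ell_i+t_j)+C_0Mt_j,\qquad |g_{j+1}-g_j|\leq C_0Mt_j(K_j+1).
\end{equation*}
We fix $M=8C_0$. Using the first inequality when $\ell_i\leq t_j$ and the second one otherwise, we get
\begin{equation*}
\frac{|g_{j+1}\cdot e_i|}{\ell_i+Mt_{j+1}}\leq
\begin{cases}
\frac12K_j+2C_0&\text{if }\ell_i\leq t_j,\\[3pt]
K_j+C(K_j+1)\,t_j/\ell_i&\text{if }\ell_i>t_j .
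\end{cases}
\end{equation*}
Thus $\widetilde K_j=\max(K_j,4C_0)$ satisfies $\widetilde K_{j+1}\leq(1+C\varepsilon_j)\widetilde K_j$, where $\varepsilon_j=\sum_{\ell_i>t_j}t_j/\ell_i$. Since $\sum_j\varepsilon_j\leq2n$, the lemma follows.
\end{proof}

\begin{lemma}\label{der}
We have $|D^kv_j|\lesssim t_j^{1-k}$ on $\Omega$ for $k=2,3$, and $|D(\chi_zG_z)|\lesssim1$.
\end{lemma}

\begin{proof}
Let $k\in\{2,3\}$ and $A_j=\max_{|\beta|=k}\sup_\Omega|\partial^\beta v_j|$. By Lemma \ref{val} and \eqref{N}, $|G_z|\lesssim t_j$ on $\Omega_z$. Since $\theta_z$ is affine, $\partial^\beta G_z=-Q_z\partial^\beta v_j$ for $|\beta|=k$. The sides of the box $\Omega_z$ have length between $t_j$ and $2t_j$. The interpolation inequality for derivatives thus gives, for $l<k$ and any $\varepsilon>0$,
\begin{equation}\label{LK}
t_j^l\sup_{\Omega_z}|D^lG_z|\leq\varepsilon t_j^kA_j+C_\varepsilon t_j .
\end{equation}
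For $|\beta|=k$, the Leibniz rule yields
\begin{equation*}
\partial^\beta v_{j+1}=\Big(1-\sum_z\chi_zQ_z\Big)\partial^\beta v_j+\CO(\varepsilon A_j)+\CO_\varepsilon(t_j^{1-k}).
\end{equation*}
The matrix in parentheses is symmetric and lies between $0$ and $1$. Consequently
\begin{equation*}
t_{j+1}^{k-1}A_{j+1}\leq2^{1-k}(1+C\varepsilon)\,t_j^{k-1}A_j+C_\varepsilon .
\end{equation*}
For $\varepsilon$ small, this shows that $t_j^{k-1}A_j$ is bounded. The last assertion then follows from \eqref{LK}.
\end{proof}

\subsection{Proof of Theorem \ref{field}}

We have $Q_z=0$ when $Mt_j<\rho(z)$. Since $\rho$ is Lipschitz, there is $c>0$ such that $v_{j+1}=v_j$ near $x$ whenever $t_j\leq c\rho(x)$. As $\rho\gtrsim h$, the sequence $(v_j)$ is stationary, and we call $v$ its limit. Near $x$ it coincides with some $v_j$ with $t_j\simeq\rho(x)$. Lemma \ref{der} gives the bounds on $D^2v$ and $D^3v$, and Lemma \ref{val} gives
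\begin{equation}\label{vt}
v(x)-\theta(x)\in C\Lambda(x)\B\subset C\big(\CB(x)+\rho(x)\B\big).
\end{equation}
Together with \eqref{t1}, this proves \eqref{v1}. By Lemma \ref{box} (ii) and \eqref{rho2}, $(v-\theta)\cdot\nabla W=\CO(\CE)$. Since $0\leq|W|\ln(\CE/|W|)\leq\CE$, we deduce \eqref{v3} from \eqref{t1}.

We now compute $Dv(x)$. Let $e$ be a unit eigenvector of $\Lambda(x)$ with eigenvalue $\ell$, and choose $j$ with $t_j\simeq\ell$. On the box $\Omega\cap(x+[-t_j,t_j]^n)$, the scalar function
\begin{equation*}
y\longmapsto e\cdot\big(v_j(y)-\theta(x)-(y-x)\ln(1/t_j)\big)
\end{equation*}
is $\CO(t_j)$, by Lemma \ref{val}, \eqref{ell} and \eqref{t3}. Its second derivatives are $\CO(1/t_j)$. Its gradient is therefore bounded, which means that $\nabla(e\cdot v_j)(x)=\ln(1/\ell)\,e+\CO(1)$.

Consider next a step $j'\geq j$ of the construction. If $x\in\Omega_z$, \eqref{N} gives $|Q_ze|\lesssim t_{j'}|N(x)^{-1}e|\leq t_{j'}/\ell$. Since $e\cdot G_z=Q_ze\cdot G_z$, Lemma \ref{der} shows that
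\begin{equation*}
\big|\nabla\big(e\cdot(v_{j'+1}-v_{j'})\big)(x)\big|\lesssim t_{j'}/\ell .
\end{equation*}
Summing over $j'\geq j$, we get $\nabla(e\cdot v)(x)=\ln(1/\ell)\,e+\CO(1)$. This holds for each vector of an orthonormal eigenbasis, and \eqref{v2} is proved.

It remains to show \eqref{v4}. By \eqref{t2} and \eqref{vt}, $v(y)\in C|\ln h|(\CB(y)+\rho(y)\B)$ at every point $y$. By continuity, we can cut the time interval into finitely many pieces, and choose on each of them $w\in C|\ln h|\CL$ such that
\begin{equation*}
|\dot x(s)-w(x(s))|\lesssim|\ln h|\,\rho(x(s)).
\end{equation*}
Let $y(s)$ be the curve starting from $x(0)$ and following these fields. Lemma \ref{flow} applies to it with $\tau\lesssim1/|\ln h|$. In particular $\rho(y(s))\simeq\rho_0:=\rho(x(0))$, and so
\begin{equation*}
|\dot x(s)-\dot y(s)|\lesssim|\ln h|\big(|x(s)-y(s)|+\rho_0\big).
\end{equation*}
Gronwall's lemma gives $|x(s)-y(s)|\lesssim\rho_0/|\ln h|$, whence $\rho(x(s))\simeq\rho_0$. By \eqref{ell}, the quadratic forms $\Lambda(x(s))^2$ and $(\Lambda_0(y(s))+\rho_0)^2$ are comparable. The logarithm being operator monotone, their logarithms differ by $\CO(1)$. Lemma \ref{flow} with $r=\rho_0$ completes the proof. \qed

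\subsection{Proof of Corollary \ref{class}}

We take $W=V(0)-V$. By \eqref{v1}--\eqref{v3} and \eqref{rho2}, there is a ball centered at $0$, independent of $h$, on which $|v|\leq1$ and
\begin{equation}\label{vir}
H_p(v\cdot\xi)=Dv\,\xi\cdot\xi-v\cdot\nabla V\geq|\xi|^2+W-Ch^{2/3}\qquad\text{wherever }W\geq0,
\end{equation}
for all small $h$. Along a trajectory of energy $V(0)-\eta$ we have $W\geq\eta$. Choose $h$ with $Ch^{2/3}\leq\eta/2$. Then $\Gamma=v\cdot\xi$ satisfies $\dot\Gamma\geq\Gamma^2+\eta/2$ as long as the trajectory stays in the ball. This is impossible on an interval longer than $\pi\sqrt{2/\eta}$. \qed

\section{Estimates near the critical point}\label{s5}

From now on we assume (A1)--(A3). Let $W$ be the Taylor polynomial of $E_0-V$ at $0$, of some degree $N\geq2\mu$. On a small cube $\Omega$ we have $W\simeq E_0-V\gtrsim|x|^{2\mu}$ and $|\nabla(V+W)|\lesssim|x|^N\lesssim W$. We apply Theorem \ref{field} to $W$, with $q=2m$, and we get
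\begin{equation}\label{vV}
-v\cdot\nabla V=W\ln(1/\CE)+\CO(\CE).
\end{equation}
The time scale of the problem is
\begin{equation}\label{T}
T=\sup_{x\in\Omega}\frac{|x|+\rho(x)}{\sqrt{\CE(x)}}\lesssim h^{1-\kappa}.
\end{equation}
To check this bound, notice that $\CE\gtrsim|x|^{2\mu}$ and $\CE\gtrsim h^{2m/(m+1)}$. Hence $|x|/\sqrt\CE\lesssim\CE^{-\frac12(1-1/\mu)}\lesssim h^{1-\kappa}$. Moreover $\rho/\sqrt\CE=h/\CE\lesssim h^{-(m-1)/(m+1)}\leq h^{1-\kappa}$, because $\mu\geq m$.

\subsection{The conjugate operator}

Let $B=B(0,\varepsilon)\subset\frac12\Omega$, with $\varepsilon$ small, and let $h$ be small depending on $\varepsilon$. We multiply $v$ by a fixed cut-off function, supported in the interior of $\Omega$ and equal to $1$ near $\frac12\Omega$. Let $\Phi_s$ be the flow of the resulting field, still denoted by $v$, and let
\begin{equation*}
A=\frac hi\Big(v\cdot\nabla+\frac12\dive v\Big),\qquad U_su=e^{isA/h}u=|\det D\Phi_s|^{1/2}\,u\circ\Phi_s .
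\end{equation*}
By \eqref{v1}, $v\cdot x>0$ on $\partial B$. Thus $\Phi_{-s}(B)\subset B$ for $s\geq0$. It follows that, for $s\geq0$, $U_s$ preserves the space $\CH_0$ of $H^1$ functions supported in $\overline B$, and that the restriction of $U_{-s}u$ to $B$ depends only on that of $u$. The commutator $\frac ih[P,A]$ is given by the form
\begin{equation*}
c(u,u')=\int h^2S\nabla u\cdot\nabla\overline{u'}-\Big(v\cdot\nabla V+\frac{h^2}4\Delta\dive v\Big)u\overline{u'},\qquad S=\tfrac12(Dv+{}^tDv).
\end{equation*}
For $u\in H^1(\R^n)$ we denote
\begin{equation*}
\Vert u\Vert_\CH^2=\int_Bh^2|\nabla u|^2+\CE|u|^2 .
\end{equation*}

\begin{lemma}\label{comm}
There is $K\geq1$, independent of $\varepsilon$ and $h$, such that for $u\in\CH_0$, $u'\in H^1$ and $s\geq0$,
\begin{gather}
K^{-1}|\ln\varepsilon|\,\Vert u\Vert_\CH^2\leq c(u,u)\leq K|\ln h|\,\Vert u\Vert_\CH^2,\label{c1}\\
\Vert U_su\Vert_\CH\leq Ke^{Ks|\ln h|^2}\Vert u\Vert_\CH,\qquad \Vert U_{-s}u'\Vert_\CH\leq Ke^{Ks|\ln h|^2}\Vert u'\Vert_\CH,\label{c2}\\
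|c(U_su,u')-c(u,U_{-s}u')|\leq Ke^{Ks|\ln h|^2}\Vert u\Vert_\CH\Vert u'\Vert_\CH,\label{c3}\\
|\<Au,u'\>|\leq K|\ln h|\,T\Vert u\Vert_\CH\Vert u'\Vert_\CH .\label{c4}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{v2} and \eqref{vV},
\begin{equation}\label{cform}
c(u,u')=\int h^2(-\ln\Lambda)\nabla u\cdot\nabla\overline{u'}+W\ln(1/\CE)\,u\overline{u'}+\CO\big(\Vert u\Vert_\CH\Vert u'\Vert_\CH\big).
\end{equation}
On $B$, both $\Lambda$ and $\CE$ lie between $h^3$ and $2\varepsilon$. Thus \eqref{c1} follows from \eqref{FP} if $\varepsilon$ is small enough.

It is enough to prove \eqref{c2} and \eqref{c3} for $s\leq|\ln h|^{-2}$, since the general case follows by iteration. Along the integral curves in $B$, \eqref{v2} and \eqref{v4} give
\begin{equation*}
D\Phi_{\pm s}=1+\CO(|\ln h|^{-1}),\qquad \nabla\ln\det D\Phi_{\pm s}=\CO(|\ln h|^{-2}\rho^{-1}),
\end{equation*}
and $\CE$ varies by a bounded factor. This proves \eqref{c2}. For \eqref{c3}, put $u''=U_{-s}u'$, and compare $c(U_su,U_su'')$ with $c(u,u'')$ by the change of variables $\Phi_s$ in \eqref{cform}. The matrix $\ln\Lambda$ is $\CO(|\ln h|)$ and varies by $\CO(1)$, by \eqref{v4}. By \eqref{v3}, $W$ varies by $\CO(\CE/|\ln h|)$, so that $W\ln(1/\CE)$ varies by $\CO(\CE)$. With the above bounds on $D\Phi_s$, the difference is $\CO(\Vert u\Vert_\CH\Vert u''\Vert_\CH)$, as required.

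Finally, $\<Au,u'\>=\frac h{2i}\int(v\cdot\nabla u)\overline{u'}-u\,(v\cdot\nabla\overline{u'})$, and $|v|\lesssim|\ln h|(|x|+\rho)\leq|\ln h|T\sqrt\CE$ by \eqref{v1}. This gives \eqref{c4}.
\end{proof}

\subsection{A differential inequality}

Let $\chi\in C_0^\infty(B)$ be equal to $1$ on $B(0,\varepsilon/2)$, and let $\mathcal C=\{\varepsilon/4<|x|<\varepsilon\}$. We write $\Vert u\Vert_{H^1_h}^2=\Vert u\Vert^2+\Vert h\nabla u\Vert^2$.

\begin{proposition}\label{loc}
Let $0<\delta<1$. If $\varepsilon$ is small enough, then for all $u\in H^2(\R^n)$, $E\in\R$ and $h$ small enough,
\begin{equation*}
\Vert\chi u\Vert^2\lesssim h^{-5\delta}T\Big(h^{-1}\Vert\chi(P-E)u\Vert\,\Vert\chi u\Vert+\Vert u\Vert^2_{H^1_h(\mathcal C)}+h^2\Vert u\Vert_{H^1_h(B)}^2\Big).
\end{equation*}
\end{proposition}

\begin{proof}
By density we may suppose that $u$ is smooth. Let $\varphi=\chi u$, $f=(P-E)\varphi$, $b_0=h^{1-\delta}$ and $b_1=h^{-3}$. For $b\in[b_0,b_1]$ we consider
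\begin{equation}\label{R}
R_b=(A+ib)^{-1}=-\frac ih\int_0^\infty e^{-sb/h}U_s\,ds,\qquad R_b^*=\frac ih\int_0^\infty e^{-sb/h}U_{-s}\,ds .
\end{equation}
Since $b/h\geq h^{-\delta}\gg|\ln h|^2$, Lemma \ref{comm} shows that $R_b$ preserves $\CH_0$ and that, for $\psi\in\CH_0$,
\begin{equation}\label{R2}
\Vert bR_b\psi\Vert_\CH\leq2K\Vert\psi\Vert_\CH,\qquad |c(bR_b\psi,\psi)-c(\psi,bR_b^*\psi)|\leq2K\Vert\psi\Vert_\CH^2 .
\end{equation}
The norm of $U_s$ on $H^3$ grows at an exponential rate $\CO(|\ln h|)$. Hence $R_b$ and $R_b^*$ preserve $H^3$, which justifies the computations below. We put
\begin{equation*}
\varphi_b=R_b\varphi,\qquad J(b)=b\,c(\varphi_b,\varphi_b)\geq0,\qquad \CF=\sup_{b_0\leq b\leq b_1}\frac bh\Big(|\<R_b\varphi,f\>|+|\<R_bf,\varphi\>|\Big).
\end{equation*}

\emph{Estimate of $J$.} From $[P,R_b]=-R_b[P,A]R_b$ we get
\begin{equation*}
c(\varphi_b,R_b^*\varphi)=-\frac ih\big(\<R_b\varphi,f\>-\<R_bf,\varphi\>\big),
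\end{equation*}
and the modulus of this quantity is at most $\CF/b$. On the other hand, $R_b^*\varphi=(1+2ibR_b^*)\varphi_b$ and $\partial_b\varphi_b=-iR_b\varphi_b$, so that
\begin{align*}
c(\varphi_b,R_b^*\varphi)&=c(\varphi_b,\varphi_b)-2i\,c(\varphi_b,bR_b^*\varphi_b),\\
J'(b)&=\re\big(c(\varphi_b,\varphi_b)-2i\,c(bR_b\varphi_b,\varphi_b)\big).
\end{align*}
By \eqref{R2} and \eqref{c1}, it follows that
\begin{equation*}
|J'(b)|\leq\frac{\CF}b+4K\Vert\varphi_b\Vert_\CH^2\leq\frac{\CF}b+\frac{4K^2}{|\ln\varepsilon|}\,\frac{J(b)}b .
\end{equation*}
We fix $\varepsilon$ such that $4K^2\leq\delta|\ln\varepsilon|$. Then $(b^\delta J)'\geq-b^{\delta-1}\CF$. By \eqref{c1} and \eqref{R2}, $J(b_1)\lesssim h^2\Vert\varphi\Vert_\CH^2$. Integrating from $b$ to $b_1$, we obtain
\begin{equation}\label{J}
J(b)\lesssim h^{-4\delta}\big(\CF+h^2\Vert\varphi\Vert_\CH^2\big),\qquad b_0\leq b\leq b_1 .
\end{equation}

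\emph{Estimate of $\varphi$.} Let $n(b)=b^2\Vert\varphi_b\Vert^2=\<b^2(A^2+b^2)^{-1}\varphi,\varphi\>$. At the endpoints we have
\begin{equation*}
\Vert\varphi\Vert^2-n(b_1)\leq h^6\Vert A\varphi\Vert^2\lesssim h^6\Vert\varphi\Vert_\CH^2,\qquad n(b_0)\lesssim\frac{b_0}{\inf\CE}J(b_0)\leq h^{-\delta}TJ(b_0),
\end{equation*}
because $h/\CE=\rho/\sqrt\CE\leq T$. Moreover $n'(b)=2b\Vert AR_b\varphi_b\Vert^2$. We apply \eqref{c4} to the functions $R_b\varphi_b$ and $AR_b\varphi_b=\varphi_b-ibR_b\varphi_b$. With \eqref{R2}, this gives
\begin{equation*}
n'(b)\lesssim|\ln h|\,T\Vert\varphi_b\Vert_\CH^2\lesssim|\ln h|\,T\,J(b)/b .
\end{equation*}
Integrating and using \eqref{J}, we find
\begin{equation}\label{phi}
\Vert\varphi\Vert^2\lesssim h^{-5\delta}T\big(\CF+h^2\Vert\varphi\Vert_\CH^2\big).
\end{equation}

\emph{Estimate of $\CF$.} We write $f=\chi(P-E)u+[P,\chi]u$. Since $\Vert bR_b\Vert\leq1$ on $L^2$, the first term contributes at most $2h^{-1}\Vert\chi(P-E)u\Vert\Vert\varphi\Vert$. The second one is supported in $\{|x|\geq\varepsilon/2\}$, and its norm is $\CO(h\Vert u\Vert_{H^1_h(\mathcal C)})$. Paired with $\mathbf 1_{\mathcal C}\varphi$, it contributes $\CO(\Vert u\Vert^2_{H^1_h(\mathcal C)})$. The rest of $\varphi$ is supported in $\{|x|\leq\varepsilon/4\}$. As $v$ is bounded, this part contributes only through times $s\gtrsim\varepsilon$ in \eqref{R}, which gives $\CO(h^\infty)\Vert u\Vert^2_{H^1_h(B)}$. The proposition now follows from \eqref{phi} and $\Vert\varphi\Vert_\CH\lesssim\Vert u\Vert_{H^1_h(B)}$.
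\end{proof}

\section{Proof of the main resolvent estimate}\label{s6}

We first check that the energies close to $E_0$ carry no other trapped trajectory. By \eqref{vV}, the inequality \eqref{vir} holds on a fixed ball, for all small $h$. For $E$ close to $E_0$, the set $K(E)$ lies over this ball, by (A3) and the upper semicontinuity of the trapped set. We average \eqref{vir} along a trapped trajectory, and then let $h\to0$. The time average of $|\xi|^2+W$ is thus $0$. Since $|E-E_0|\lesssim|\xi|^2+W$ on this trajectory, $E=E_0$. Hence there is $\eta\in\,]0,E_0/4[$ such that $(0,0)$ is the only trapped point in $p^{-1}(I')$, where $I'=[E_0-2\eta,E_0+2\eta]$.

We may suppose that $1/2<\alpha\leq1$. Let $|E-E_0|\leq\eta$, $0<\gamma\leq1$, and $u=(P-E-i\gamma)^{-1}f$. We write $\Vert u\Vert_{\pm}=\Vert\<x\>^{\pm\alpha}u\Vert$. Taking the imaginary part of $\<f,u\>$ gives
\begin{equation}\label{flux}
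\gamma\Vert u\Vert^2\leq\Vert f\Vert_+\Vert u\Vert_- .
\end{equation}
The estimate away from the critical point is a standard commutator argument (compare \cite{VaZw} and \cite[Section 3]{ABR}).

\begin{lemma}\label{exter}
If $\chi_0\in C_0^\infty(\R^n;[0,1])$ is equal to $1$ near $0$, then
\begin{equation*}
\Vert(1-\chi_0)u\Vert_-^2\lesssim h^{-1}\Vert f\Vert_+\Vert u\Vert_-+\Vert f\Vert_+^2+h\Vert u\Vert_-^2 .
\end{equation*}
\end{lemma}

\begin{proof}
The construction of C.~G\'erard and J.~Sj\"ostrand \cite[Appendix]{GeSj} provides a smooth function $G$, equal to $x\cdot\xi$ for large $|x|$, such that $H_pG\geq0$ on $p^{-1}(I')$, and $H_pG\gtrsim1$ there outside any prescribed neighborhood of the trapped set. We take this neighborhood inside $\{\chi_0=1\}$.

Let $\omega$ be a smooth function such that $\omega=1$ on $[0,1]$, $(r\omega)'>0$, and $r\omega(r)=C-r^{1-2\alpha}$ for large $r$. For $R$ large, $r=|x|/R\geq1$ and $p\in I'$, we have
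\begin{equation*}
H_p\big(\omega(r)\,x\cdot\xi\big)\geq\min\big(\omega,(r\omega)'\big)|\xi|^2-\omega|x\cdot\nabla V|\gtrsim r^{-2\alpha},
\end{equation*}
by (A1). Let $\psi\in C_0^\infty(I')$ be equal to $1$ near $[E_0-\eta,E_0+\eta]$, and let $g=\psi(p)^2\omega(|x|/R)G$. This is a symbol of order $0$ in $x$, compactly supported in $\xi$, and
\begin{equation*}
H_pg\gtrsim\<x\>^{-2\alpha}(1-\chi_0)^2\psi(p)^2 .
\end{equation*}
Since $H_pg$ has order $-1$ in $x$, the sharp G\aa rding inequality for such symbols gives
\begin{equation*}
\Vert(1-\chi_0)\psi(P)u\Vert_-^2\lesssim h^{-1}\big|\<[P,\Op(g)]u,u\>\big|+h\Vert\<x\>^{-1}u\Vert^2+h^2\Vert u\Vert_-^2 .
\end{equation*}
The operator $\Op(g)$ is bounded on the weighted spaces. By \eqref{flux}, the first term on the right is then $\CO(h^{-1}\Vert f\Vert_+\Vert u\Vert_-)$. Lastly, $\Vert(1-\psi(P))u\Vert\lesssim\Vert f\Vert$ by the spectral theorem.
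\end{proof}

Let $0<5\delta<2-\kappa$, and take $\varepsilon$ and $\chi$ as in Proposition \ref{loc}. We choose $\chi_0$ supported in $B(0,\varepsilon/8)$. Elliptic regularity gives
\begin{equation*}
\Vert u\Vert_{H^1_h(\mathcal C)}\lesssim\Vert(1-\chi_0)u\Vert_-+\Vert f\Vert,\qquad \Vert u\Vert_{H^1_h(B)}\lesssim\Vert u\Vert_-+\Vert f\Vert .
\end{equation*}
By \eqref{flux}, we also have $\Vert\chi(P-E)u\Vert\Vert\chi u\Vert\lesssim\Vert f\Vert_+\Vert u\Vert_-$. Proposition \ref{loc}, Lemma \ref{exter} and \eqref{T} now yield
\begin{equation*}
\Vert u\Vert_-^2\lesssim h^{1-\kappa-5\delta}\Big(h^{-1}\Vert f\Vert_+\Vert u\Vert_-+\Vert f\Vert_+^2+h\Vert u\Vert_-^2\Big).
\end{equation*}
The last term is absorbed by the left hand side, since $\kappa+5\delta<2$. Therefore $\Vert u\Vert_-\lesssim h^{-\kappa-5\delta}\Vert f\Vert_+$, uniformly in $E$ and $\gamma$. Letting $\gamma\to0$, we obtain Theorem \ref{main}, since $\delta$ is arbitrarily small. \qed

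\appendix

\section{Lower bounds for the resolvent}\label{sa}

We prove Theorem \ref{lower}. If $u\in C_0^\infty$, then $u=(P-E-i0)^{-1}(P-E)u$. Thus, for $u$ supported in a fixed ball,
\begin{equation}\label{qm}
\CN(E,h)\gtrsim\Vert u\Vert\,/\,\Vert(P-E)u\Vert .
\end{equation}
For (i), it is enough to take $u(x)=u_0(h^{-1/(m+1)}x)$ with $0\neq u_0\in C_0^\infty$.

For (ii), let $\mu=km$, and write $x=(y,z)\in\R^{n-1}\times\R$. We set
\begin{equation*}
W=|y|^{2m}-z^{2k(m-1)}|y|^2+2z^{2km}=z^{2km}w(y/z^k),\qquad w(s)=|s|^{2m}-|s|^2+2 .
\end{equation*}
Then $W\simeq|y|^{2m}+z^{2km}$. Let $V=F(W)$, where $F(t)=E_0-t$ near $0$, $F'<0$, and $F$ is rapidly decreasing with all its derivatives. Assumptions (A1) and (A2) hold with the prescribed $m$ and $\mu$. So does (A3), because
\begin{equation*}
H_p(k\,y\cdot\xi_y+z\xi_z)=k|\xi_y|^2+\xi_z^2-2km\,F'(W)W
\end{equation*}
is positive except at $(0,0)$. Near $0$ and for $z>0$, in the variable $s=y/z^k$,
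\begin{equation*}
-\frac{h^2}2\Delta_y-W=z^{2km}\Big(-\frac{\hbar^2}2\Delta_s-w(s)\Big),\qquad \hbar=\hbar(z)=hz^{-k(m+1)} .
\end{equation*}
Since $m\geq2$, the potential $-w$ has a non-degenerate local minimum at $s=0$. For any $N$, the harmonic approximation \cite[Chapters 3 and 4]{DiSj} gives a real polynomial $e(\hbar)=-2+\CO(\hbar)$ and a function $\psi(s,\hbar)$ supported in $|s|\leq1$, with $\Vert\psi\Vert\simeq1$, such that
\begin{equation*}
\Big\Vert\Big(-\frac{\hbar^2}2\Delta_s-w-e(\hbar)\Big)\psi\Big\Vert=\CO(\hbar^N).
\end{equation*}
The function $\hbar^{(n-1)/4}\psi$ is a cut-off times a finite sum of terms $\hbar^{j/2}H_j(s/\sqrt\hbar)$, each $H_j$ being a polynomial times a Gaussian. Hence $\psi$ stays bounded in $L^2$ under repeated application of $s\cdot\partial_s$ and $\hbar\partial_\hbar$.

Let $0<\delta<1$ and $z_0=h^{(1-\delta)/(k(m+1))}$, so that $\hbar\simeq h^\delta$ for $z\simeq z_0$. With $0\neq\chi\in C_0^\infty(]1,2[)$, we put
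\begin{equation*}
u=e^{i\phi(z)/h}a(y,z),\qquad a=\chi(z/z_0)\,z^{-k(n-1)/2}\psi\big(y/z^k,\hbar(z)\big),\qquad \phi'(z)=z^{km}\sqrt{-2e(\hbar(z))}.
\end{equation*}
Then
\begin{equation*}
(P-E_0)u=e^{i\phi/h}\Big(-ih\phi'\partial_z-\frac{ih}2\phi''-\frac{h^2}2\partial_z^2\Big)a+\CO_{L^2}\big(h^{\delta N}\Vert u\Vert\big).
\end{equation*}
We have $\Vert\partial_z^ja\Vert\lesssim z_0^{-j}\Vert u\Vert$, $\phi'=\CO(z_0^{km})$, $\phi''=\CO(z_0^{km-1})$ and $h/z_0\leq z_0^{km}$. For $N$ large this gives $\Vert(P-E_0)u\Vert\lesssim hz_0^{km-1}\Vert u\Vert$. By \eqref{qm},
\begin{equation*}
\CN(E_0,h)\gtrsim h^{-1}z_0^{1-km}=h^{-1-(1-\delta)(\kappa-1)},
\end{equation*}
which proves (ii).

For (iii), let $W(x)=e^{\omega(\ln|x|)}$ near $0$, where $\omega'(s)=-1+|s|(1+\sin s)$ for $s$ large and negative. Then $\omega(s)=-s^2/2+\CO(|s|)$, and $W$ is smooth and flat at $0$. Starting from a small sphere on which $\omega'>0$, we extend $W$ as a non-decreasing radial function equal to $E_0$ for large $|x|$. Let $V=E_0-W$. On $p^{-1}(E_0)$ we have $H_p(x\cdot\xi)=2W+x\cdot\nabla W$, which is positive for $x\neq0$ since $\omega'\geq-1$. Thus (A3) holds. However, $\omega'$ changes sign infinitely often. Hence $V$ has spherical wells whose bottom levels accumulate at $E_0$. Given $\eta$, choose such a well at a level within $\eta/2$ of $E_0$. The first Dirichlet eigenfunction of a neighborhood of this well, once cut off, is a quasimode with error $\CO(e^{-c/h})$, by the Agmon estimates \cite[Chapter 6]{DiSj}. We conclude with \eqref{qm}. \qed

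\end{document}
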